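\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\Hy{{\mathbb H}}
\def\D{{\mathcal D}}
\def\RR{{\mathcal R}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{Finiteness theorems for reflective automorphic forms}
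\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gritsenko and Nikulin that, up to scaling, only finitely many lattices of signature $(n,2)$, $n\ge3$, carry a reflective automorphic form. The same holds over all totally real fields and for Hermitian lattices of signature $(n,1)$. In large dimensions reflective forms do not exist even for non-arithmetic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the type IV domain of the group $\mathrm O(n,2)$ or the complex ball of the group $\mathrm U(n,1)$. A \emph{reflection} of $\D$ is an automorphism of finite order whose fixed set is a complex hypersurface, called its \emph{mirror}. Suppose that a discrete group $\Gamma$ acts on $\D$ with finite covolume. An automorphic form is \emph{reflective} if its divisor is supported on the mirrors of $\Gamma$. Such forms occur as denominators of Lorentzian Kac--Moody algebras, as discriminants of families of K3 surfaces, and as Jacobians of free algebras of modular forms.

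In real hyperbolic geometry there are only finitely many maximal arithmetic reflection groups~\cite{ABSW,N07}, and in large dimensions there are no reflection groups of finite covolume at all~\cite{Vi,Pr,Kh}. Belolipetsky~\cite{Bel} gave a short proof of both statements for congruence groups, and ended his paper by turning to $\mathrm{PO}(n,2)$ and $\mathrm{PU}(n,1)$. As he notes, in the first of these groups the normal subgroup theorem makes generation by reflections a weak condition. Gritsenko and Nikulin~\cite{GN} proposed that here a reflective form should take the place of a Coxeter polyhedron of finite volume. They conjectured that up to scaling there are only finitely many integral lattices of signature $(n,2)$, $n\ge3$, which admit such a form.

We prove this conjecture in Theorem~\ref{thm:fin}. The forms may be meromorphic and their multiplicities are arbitrary. The theorem covers quadratic lattices over all totally real fields and Hermitian lattices over all CM fields, with all fields and all $n\ge3$ taken together. Theorem~\ref{thm:dim} says that for large $n$ no group of finite covolume, arithmetic or not, has a reflective form. These results can be compared with the following earlier ones. Ma proved the conjecture for holomorphic forms that vanish only on mirrors of vectors of norm $2$ when $n\ge7$~\cite{Ma1}, and for holomorphic forms of bounded \emph{slope} when $n\ge4$~\cite{Ma2}; the slope is the largest multiplicity divided by the weight. Looijenga~\cite{Lo} related reflective forms to hyperbolic reflection groups at the cusps. Wang~\cite{Wa} obtained classification and finiteness results for lattices which split off hyperbolic planes, and Li and Wang~\cite{LW} recently showed that the forms with simple zeros are finite in number. For the ball, Maeda and Ohara~\cite{MO} proved finiteness for bounded slope over imaginary quadratic fields of odd discriminant. As far as we know, the general case was open for both domains.

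The usual approach compares the weight of the form with the volume of its divisor (cf.~\cite{Bru}), which gives no information when the slope is large. Our main new ingredient is to intersect the divisor with itself. A mirror has negative normal bundle, so distinct mirrors are forced to meet often, and the resulting inequality is homogeneous in the multiplicities. We show that in large dimensions mirrors meet exponentially rarely. In a fixed dimension, frequent intersections produce an irreducible system of mirrors within bounded distance of one point. This is an analogue of Nikulin's method of narrow parts of polyhedra~\cite{N80}. We borrow the use of the height gap theorem from Fisher and Hurtado~\cite{FH}, and the use of Furstenberg's lemma from the theory of invariant random subgroups~\cite{7s,Ge}. Tubes around mirrors were used in the real hyperbolic case by Raimbault~\cite{Rai}.

Section~\ref{sec:prelim} contains the definitions and the self-intersection formula. The geometric estimates are proved in Section~\ref{sec:bounds}, and the main results in Section~\ref{sec:fin}. In Section~\ref{sec:disc} we discuss some consequences and open questions.

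\section{Mirrors, re\-flec\-tive forms and a formula for volumes}\label{sec:prelim}

We treat two cases in parallel:
\[
\text{\emph{orthogonal}: } \K=\R,\ p=2,\ \kappa=1;\qquad
\text{\emph{unitary}: } \K=\C,\ p=1,\ \kappa=2.
\]
Let $V$ be a vector space over $\K$ with a symmetric or Hermitian form $\la\ ,\ \ra$ of signature $(n,p)$. We always assume that $n\ge3$. Put $V_\C=V\otimes_\K\C$. The domain $\D=\D(V)$ is the space of negative definite $p$-dimensional subspaces of $V$. It is the projectivization of a cone $\mathcal C\subset V_\C$. In the unitary case $\mathcal C$ consists of the negative vectors. In the orthogonal case it is one of the two components of $\{\xi:\la\xi,\xi\ra=0,\ \la\xi,\bar\xi\ra<0\}$, the form being extended bilinearly. Let $G$ be the group of isometries of $V$ preserving $\mathcal C$. A subgroup $\Gamma\subset G$ is \emph{cofinite} if it contains the scalars of $G$ and, modulo scalars, is discrete of finite covolume.

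\begin{definition}
A \emph{root} of $\Gamma$ is a vector $r$ with $\la r,r\ra=1$ such that $\Gamma$ contains a reflection
\[
\sigma=1+(\zeta-1)\pi_r,\qquad \pi_r=\la\,\cdot\,,r\ra r,\quad \zeta\ne1.
\]
Its \emph{mirror} is $\D(r^\perp)$. An \emph{automorphic form} of weight $w$ is a holomorphic function on $\mathcal C$, homogeneous of degree $-w$ and invariant under a finite index subgroup of $\Gamma\cap\SL(V)$. A quotient of two automorphic forms is \emph{reflective} if its divisor is non-zero and supported on mirrors of $\Gamma$. If such a form exists, we call $\Gamma$ reflective.
\end{definition}

Forms with a character of finite order, or of rational weight, are included after raising them to a power.

\begin{definition}
Let $k$ be a totally real number field. Let $\ell=k$ in the orthogonal case, and let $\ell$ be a totally imaginary quadratic extension of $k$ in the unitary case. A quadratic or Hermitian $\mathcal O_\ell$-lattice $L$ is \emph{admissible} if it has signature $(n,p)$ at one infinite place and is definite at all the others. The automorphisms of $L$ lying in $G$ generate, together with the scalars, a cofinite group $\Gamma_L$. We call $L$ \emph{reflective} if $\Gamma_L$ is. To \emph{scale} $L$ is to multiply its form by an element of $k^*$.
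\end{definition}

For $x\in\D$ write $v=v_++v_-$ with $v_-\in x$ and $v_+\perp x$, and put $|v|_x^2=\la v_+,v_+\ra-\la v_-,v_-\ra$. This is a positive definite norm with $|\la v,v'\ra|\le|v|_x|v'|_x$. The associated operator norm is denoted by $\|\cdot\|_x$. A root satisfies $|r|_x\ge1$, with equality exactly on its mirror. We measure distances in $\D$ by the invariant metric
\[
\rho(x,y)=\max_{v\ne0}\bigl|\log(|v|_x/|v|_y)\bigr|.
\]

Fix a cofinite group $\Gamma$ and a neat subgroup $\Gamma'$ of finite index in $\Gamma\cap\SL(V)$ which is normal in $\Gamma$. When a reflective form is given, we choose $\Gamma'$ so that the form is invariant. The quotient $X=\Gamma'\backslash\D$ is quasi-projective and has Baily--Borel and toroidal compactifications; for non-arithmetic ball quotients see~\cite{Mok}. Let $\omega$ be the invariant Chern form of the bundle $\mathcal L$ of forms of weight one. If $Z$ is the whole domain, a mirror, or the intersection of two mirrors, we denote its stabilizer in $\Gamma'$ by $\Gamma'_Z$ and put
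\[
\vol(Z)=\int_{\Gamma'_Z\backslash Z}\omega^{\dim Z}.
\]
We use the same notation for invariant subsets of $Z$. The images in $X$ of the mirrors and of their intersections are components of fixed loci of finite groups of automorphisms, so they are algebraic and finite in number. The number $\vol(Z)$ is the $\mathcal L$-degree of the compactified quotient~\cite{Mu,Mok}. \emph{Sums over mirrors $F$, or over ordered pairs $(F,F')$ of distinct intersecting mirrors, are always taken modulo $\Gamma'$. For fixed $F$, sums over $F'$ are taken modulo $\Gamma'_F$.}

Two distinct mirrors $F,F'$ with roots $r,r'$ meet if and only if the plane $U=\Span(r,r')$ is positive definite. They then meet transversally in $Z=\D(W)$, where $W=U^\perp$ has signature $(n-2,p)$. Let $\nu(Z)$ be the number of mirrors containing $Z$. The reflections in these mirrors generate a finite group. The group $\Gamma'_Z$ normalizes it, and centralizes it because the commutators lie in the torsion-free group $\Gamma'$. So $\Gamma'_Z$ preserves each mirror through $Z$.

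Let $u\in U$ be a unit vector orthogonal to $r$. The \emph{foot} of a point $y\in F$ is its orthogonal projection $x\in Z$ to $W$. We have
\begin{equation}\label{eq:foot}
|u|_y^2=\cosh2\rho(x,y),\qquad |r'|_y\le|u|_y.
\end{equation}
The \emph{tube of size $R$} over $A\subset Z$ consists of the points $y\in F$ with foot in $A$ and $|u|_y\le R$. Put $d=n-1$ and $|u|_y^2=1+2s$. In polar coordinates around $Z$ the volume element of $F$ is $\frac{\kappa d}2(1+s)^{\kappa d/2-1}ds$ times that of $Z$. Hence the volume of the tube modulo $\Gamma'_Z$ is
\begin{equation}\label{eq:tube}
v(R)\vol(A),\qquad v(R)=\Bigl(\frac{1+R^2}2\Bigr)^{\kappa(n-1)/2}-1.
\end{equation}
If each point of $F$ lies in at most $N$ tubes of a $\Gamma'_F$-invariant family, then the volumes \eqref{eq:tube}, summed over the orbits, add up to at most $N\vol(F)$. We use this remark repeatedly.

Let $f$ be a reflective form of weight $w$ with divisor $\sum m_FF$. For a mirror $F$ with root $r$, let $f_F$ be the restriction of $f(\xi)/\la\xi,r\ra^{m_F}$ to the cone over $F$. This is the \emph{quasi-pullback} of $f$. It is a non-zero meromorphic form of weight $w+m_F$, possibly with a unitary character which is trivial at the cusps, and its divisor on $F$ is $\sum_{F'\ne F}m_{F'}(F\cap F')$.

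\begin{prop}\label{prop:id}
We have
\begin{equation}\label{eq:id}
w^2\vol(\D)+\sum_Fm_F^2\vol(F)=\sum_{(F,F')}m_Fm_{F'}\vol(F\cap F')+\beta.
\end{equation}
Here $\beta=0$ except in the orthogonal case with $n=3$. In that case
\[
\beta=\sum_Fm_F\sum_B\ord_B(f_F)\deg(B),
\]
where $B$ runs over the one-dimensional boundary components of $\Gamma'_F\backslash F$ and $\deg$ is the $\mathcal L$-degree.
\end{prop}

\begin{proof}
Consider a non-zero meromorphic form of weight $w'$ on a $d$-dimensional quotient, and intersect its divisor on a smooth toroidal compactification with $\mathcal L^{d-1}$. A unitary character does not affect the result. We find that $w'$ times the volume of the quotient equals the volume of the interior divisor plus the contributions of the boundary divisors. A boundary divisor contributes only if it maps onto a Baily--Borel boundary component of dimension $d-1$. These components have dimension at most $1$, and dimension $0$ in the unitary case. Applying this to $f$ and to $f_F$ gives
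\begin{gather*}
w\vol(\D)=\sum_Fm_F\vol(F),\\
(w+m_F)\vol(F)=\sum_{F'}m_{F'}\vol(F\cap F')+\sum_B\ord_B(f_F)\deg(B),
\end{gather*}
where the last sum is present only in the orthogonal case with $n=3$. Multiply the second equation by $m_F$, sum over $F$, and use the first one.
\end{proof}

\section{Bounds for intersections of mirrors}\label{sec:bounds}

In this section $\Gamma$ is any cofinite group. A constant is called \emph{absolute} if it depends neither on $\Gamma$ nor on $n$.

We need the theorem of Zassenhaus and Kazhdan--Margulis~\cite[Theorem~8.16]{Rag}: every Lie group has a neighbourhood of the identity whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. It has the following consequence.

\smallskip
\noindent$(*)$ \emph{There is an absolute $\e_1>0$ with the following property. Let $c,c'\in\Gamma\cap\SL(V)$ satisfy $\|c-1\|_x\le\e_1$ and $\|c'-1\|_x\le\e_1$, and suppose that the images of $c-1$ and $c'-1$ span a space of dimension at most $3$. Then $c$ and $c'$ are simultaneously triangularizable on $V_\C$, and each preserves the generalized eigenspaces of the other.}
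\smallskip

Indeed, $x$ and the two images span a non-degenerate subspace of dimension at most $5$, and $c,c'$ act trivially on its orthogonal complement. So it suffices to apply the theorem to $\GL_5(\C)$. The two conclusions hold in any connected nilpotent linear group.

An \emph{$\e$-neighbour} of a root $r$ at $x$ is a root $\gamma r$, $\gamma\in\Gamma$, which is not proportional to $r$ and satisfies $|\gamma r-r|_x\le\e$. If there is none, $r$ is \emph{$\e$-isolated} at $x$.

\begin{lemma}\label{lem:close}
There is an absolute $\e_0\in(0,1)$ such that, for $x$ on the mirror of $r$, the $\e_0$-neighbours of $r$ at $x$ all lie either in one non-degenerate plane containing $r$, or in $\K r\oplus J$ for one totally isotropic subspace $J\subset r^\perp$. In particular, together with $r$ they span a space of dimension at most $p+1$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Gamma$ be a reflection in $r$ with eigenvalue $\zeta$, and let $r_i=\gamma_ir$, $i=1,2$, be two neighbours. Put $\sigma_i=\gamma_i\sigma\gamma_i^{-1}$ and $c_i=\sigma\sigma_i^{-1}$. If $\e_0$ is small, then $(*)$ applies to $c_1,c_2$. The image of $c_i-1$ lies in the plane $P_i=\Span(r,r_i)$. On this plane $c_i$ has determinant $1$ and trace
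\[
2+|\zeta-1|^2\bigl(|\la r,r_i\ra|^2-1\bigr).
\]

Suppose that $P_1$ is non-degenerate. Then the trace is not $2$, so $P_1$ is the sum of the generalized eigenspaces of $c_1$ with eigenvalues other than $1$. It is therefore preserved by $c_2$. Thus $c_2^{-1}r=\zeta^{-1}\sigma_2r$ lies in $P_1$, and since $\la r,r_2\ra\ne0$ we get $r_2\in P_1$.

Suppose that both planes are degenerate. After multiplying $r_i$ by a scalar, we have $r_i=r+v_i$ with $v_i\perp r$ isotropic. Then $c_i$ is unipotent, and direct computation gives $(c_i-1)^2=-|\zeta-1|^2\la\,\cdot\,,v_i\ra v_i$. By simultaneous triangularization the product of these two operators has trace zero. Hence $\la v_1,v_2\ra=0$.
\end{proof}

The next lemma is based on Furstenberg's lemma~\cite{Fu}: if a connected semisimple Lie group without compact factors acts linearly on a vector space, then every finite invariant measure on a Grassmannian is supported on invariant subspaces.

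\begin{lemma}\label{lem:furst}
Let $W\subset V$ have signature $(d,p)$ with $d\ge1$, and let $\Lambda$ be a discrete group of isometries of $W$ acting freely on $\D(W)$ with finite covolume. Let $Y=W$ or, in the unitary case, $Y=\Sym^2W$. Suppose that subspaces $S_t(x)\subset Y$, where $x\in\D(W)$ and $t>0$, are taken from a countable collection, depend measurably and $\Lambda$-equivariantly on $x$, and satisfy
\[
S_t(x)\subset S_{t'}(y)\quad\text{whenever}\quad t'\ge te^{\rho(x,y)}.
\]
Let $\eta>0$.
\begin{enumerate}[(1)]
\item There is $T=T(\eta,d)$ such that, for every $t$, the points with $S_t(x)\ne0$ and $S_{Tt}(x)\ne Y$ occupy at most the fraction $\eta$ of the volume of $\Lambda\backslash\D(W)$.
\item If $Y=W$, there is $T=T(\eta)$, independent of $d$, for which the same is true of the points with $S_t(x)\ne0$ and $\dim S_{Tt}(x)\le p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a subspace \emph{small} if it is non-zero and is proper in case~(1), or of dimension at most $p$ in case~(2). For an equivariant function $S$ from $\D(W)$ to the given collection, call $x$ \emph{$j$-stable} if $S$ is constant, with a small value, on the closed ball of radius $j$ about $x$.

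Let $N=\dim Y$ in case~(1) and $N=p$ in case~(2), and take $T=e^{2Nj}$. If $x$ is one of the points in question, then the spaces $S_{te^{2ij}}(x)$, $0\le i\le N$, form an increasing chain of small subspaces. Two consecutive ones coincide, so $x$ is $j$-stable for one of the $N$ functions $S_{te^{(2i+1)j}}$. It is thus enough to show that the fraction of $j$-stable points tends to $0$ as $j\to\infty$, uniformly in $\Lambda$ and $S$, and in case~(2) also in $d$.

Consider case~(1). Let $\widehat H$ be the isometry group of $W$, and let $H$ be $\mathrm{SO}_0(W)$ or $\mathrm{SU}(W)$. Fix $o\in\D(W)$. Let $\Omega_j\subset\Lambda\backslash\widehat H$ be the set of $g$ such that $go$ is $j$-stable. Restrict the invariant probability measure to $\Omega_j$, and let $\mu_j$ be its image under the map $g\mapsto g^{-1}S(go)$. This is a measure on the compact space of proper non-zero subspaces of $Y$. If $h\in H$ and $\rho(o,ho)\le a$, then $\Omega_{j+a}h\subset\Omega_j$, and
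\[
(h^{-1})_*\mu_{j+a}\le\mu_j .
\]
So the average $\bar\mu_j=(\mu_1+\dots+\mu_j)/j$ has mass at least that of $\Omega_j$, and for integer $a$ it satisfies $(h^{-1})_*\bar\mu_j\le\bar\mu_j$ up to an error of mass $a/j$. If the assertion failed, a weak limit of such averages would be a non-zero $H$-invariant measure. As $H$ acts irreducibly on $Y$, this contradicts Furstenberg's lemma.

In case~(2), fix a subspace $W_0\subset W$ of signature $(1,p)$ containing $o$. Replace $H$ by the corresponding group $H_0$ of $W_0$, and replace $g^{-1}S(go)$ by its orthogonal projection to $W_0$. The projection commutes with $H_0$. Its value is a proper subspace because $\dim W_0=p+1$. It is non-zero for almost all $g$, because for a fixed $S\ne0$ the condition $g^{-1}S\perp W_0$ defines a proper analytic subset of each component of $\widehat H$. The previous argument now takes place on a Grassmannian of $W_0$, which does not depend on $d$.
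\end{proof}

The following count uses the polynomial method for systems of lines with few angles, cf.~\cite{Ko}.

\begin{lemma}\label{lem:poly}
For every $\e>0$ there are $\delta\in(0,\frac12]$ and $C$, depending only on $\e$, with the following property. For any $y\in\D$, at most $n^C$ mirrors have a root $r$ which is $\e$-isolated at $y$ and satisfies $|r|_y^2\le1+2\delta$.
\end{lemma}

\begin{proof}
Let $r,r'$ be two such roots, neither proportional nor orthogonal. Let $\sigma,\sigma'\in\Gamma$ be reflections in them, and let $P=\Span(r,r')$. Let $b$ bound the size of an $(\e/2)$-separated subset of the ball of radius $4$ in $\C^2$. The operators $\sigma^{\pm1},\sigma'^{\pm1}$ have norm $1+O(\sqrt\delta)$ at $y$. So we can choose $\delta$ such that all words of length at most $b$ in them have norm at most $2$.

If $\gamma,\gamma'$ are such words and $\gamma r,\gamma'r$ are not proportional, then
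\[
|\gamma r-\gamma'r|_y\ge\tfrac12|r-\gamma^{-1}\gamma'r|_y>\e/2.
\]
Hence these words move the line $\K r$ to at most $b$ lines in $P$. The set of lines reached by words of length at most $j$ must then stop growing for some $j<b$, so the whole orbit of $\K r$ under $\la\sigma,\sigma'\ra$ has at most $b$ elements. The same is true of $\K r'$. The union of the two orbits contains the three distinct lines spanned by $r$, $r'$ and $\sigma'r$. Therefore the image of $\la\sigma,\sigma'\ra$ in $\mathrm{PGL}(P_\C)$ is finite, of order at most $(2b)!$.

The number $|\la r,r'\ra|^2=\tr(\pi_r\pi_{r'})$ is determined by the relative position of the eigenlines of $\sigma$ and $\sigma'$ in $P$. There are finitely many conjugacy classes of subgroups of bounded order in $\mathrm{PGL}_2(\C)$, so this number lies in a finite set $\Theta$ depending only on $b$. It is not equal to $1$: otherwise $\sigma$ and $\sigma'$ would have exactly one common eigenline in $P$, and their commutator would have infinite order. So we may assume that $1\notin\Theta$, and we add $0$ to $\Theta$.

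The polynomial
\[
\varphi_r(A)=\prod_{\theta\in\Theta}\bigl(\tr(\pi_rA)-\theta\bigr),\qquad A\in\operatorname{End}(V),
\]
is non-zero at $\pi_r$ and vanishes at $\pi_{r'}$ for all the other mirrors being counted. These polynomials are therefore linearly independent, and their number is at most $((n+2)^2+1)^{|\Theta|}\le n^{3|\Theta|}$.
\end{proof}

\begin{prop}\label{prop:sparse}
There are absolute positive constants $c_0,\nu_0,\delta,C$, with $c_0\nu_0\ge2$, such that for every mirror $F$:
\begin{enumerate}[(1)]
\item if $\nu_1\ge\nu_0$, then
\[
\sum_{F':\ \nu(F\cap F')>\nu_1}\vol(F\cap F')\le\frac{2n}{c_0}(c_0\nu_1)^{2-n}\vol(F);
\]
\item $\displaystyle\sum_{F'}\vol(F\cap F')\le M(n)\vol(F)$, where
\[
M(n)=\frac{2n^C}{(1+\delta)^{(n-1)/2}-1}+\frac{2n}{c_0}\,2^{2-n}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z=F\cap F'$ and $\nu=\nu(Z)$, and keep the notation $r,r',u,U,W$ of Section~\ref{sec:prelim}. The reflections in the mirrors through $Z$ act on the projective line of $U_\C$ as a finite subgroup of $\mathrm{SO}(3)$. Either this subgroup is cyclic and there are just two orthogonal mirrors, or it has order at most $60$, or it is dihedral of order $2m$ with $m/2\le\nu\le2m+2$. Consequently there is an absolute $C_1$ with two properties. First, non-proportional roots in $U$ are at distance at least $1/(C_1\nu)$ from each other. Second, if $\nu>C_1$, then $\Gamma$ contains an element $c_Z$ which is trivial on $W$ and has eigenvalues $e^{\pm i\theta}$ on $U_\C$, with $0<\theta\le C_1/\nu$. (Take the square of a suitable commutator.)

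(1) Let $y\in F$, so that $|r|_y=1$. In the unitary case $\|c_Z-1\|_y\le4\theta|u|_y^2$. In the orthogonal case $c_Z$ is a rotation of the plane $\Span(r,u)$, and $\|c_Z-1\|_y\le2\theta|u|_y+\theta^2|u|_y^2$. So there is an absolute $c_0$ such that $\|c_Z-1\|_y\le\e_1$ on the tube over $Z$ of size $R$, where $R^\kappa=2c_0\nu$. Take $\nu_0\ge\max(C_1,2/c_0)$. For $\nu>\nu_0$ we have
\[
v(R)\ge(c_0\nu)^{n-1}-1\ge\tfrac12(c_0\nu)^{n-1}.
\]

Suppose that $y$ lies in the tubes over two different intersections $Z_1,Z_2\subset F$ of this kind, with planes $U_i=\Span(r,u_i)$. By $(*)$, the element $c=c_{Z_2}$ preserves $U_1$. Hence $(c-1)U_1\subset U_1\cap U_2=\K r$. It follows that $c$ preserves $\K r$ and $r^\perp$, and that $(c-1)u_1\in\K r\cap r^\perp=0$. Thus $u_1\perp u_2$. So each point of $F$ lies in at most $n$ tubes, and
\[
\sum_{Z\subset F:\ \nu(Z)>\nu_0}(c_0\nu(Z))^{n-1}\vol(Z)\le2n\vol(F).
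\]
Each $Z$ arises from fewer than $\nu(Z)$ mirrors $F'$, and (1) follows.

(2) In view of (1), we need only consider the $F'$ with $\nu\le\nu_0$. For $x\in Z$, let $S_t(x)$ be the orthogonal projection to $W$ of the span of the $t$-neighbours of $r'$ at $x$. By Lemma~\ref{lem:close}, $\dim S_{\e_0}(x)\le p$. By Lemma~\ref{lem:furst}(2) with $\eta=\frac12$, there is an absolute $\e>0$ such that $S_{2\e}(x)=0$ on a subset $A(F')\subset Z$ of at least half the volume. At such points all $2\e$-neighbours of $r'$ lie in $U$. We may assume that $2\e<1/(C_1\nu_0)$, and then $r'$ is $2\e$-isolated on $A(F')$.

Take $\delta$ and $C$ from Lemma~\ref{lem:poly} for this $\e$. Let $y$ lie in the tube over $A(F')$ of size $\sqrt{1+2\delta}$, and let $x$ be its foot. By \eqref{eq:foot} we have $e^{\rho(x,y)}\le2$ and $|r'|_y^2\le1+2\delta$. So $r'$ is $\e$-isolated at $y$, and by Lemma~\ref{lem:poly} the point $y$ lies in at most $n^C$ such tubes. Now \eqref{eq:tube} gives the first term of $M(n)$.
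\end{proof}

It remains to bound the boundary term in \eqref{eq:id}. It cannot be omitted: the mirrors on which Igusa's form of weight $10$ vanishes are pairwise disjoint.

\begin{lemma}\label{lem:bdry}
In the orthogonal case with $n=3$, let $F^\circ$ be the set of points of a mirror $F$ at which its root is not $\e_0$-isolated. Then
\[
\beta\le32\pi\e_0^{-2}\sum_Fm_F^2\vol(F^\circ).
\]
\end{lemma}

\begin{proof}
We may assume that $X$ is not compact. By Margulis' arithmeticity theorem, $\Gamma$ is then commensurable with $\Gamma_L$ for a $\Z$-lattice $L$, and the one-dimensional boundary components correspond to rational isotropic planes $I$. Fix $I$. Choose real coordinates in which the quadratic form is $x_3^2-x_2x_4-x_1x_5$ and $I$ is spanned by the first two basis vectors. The vectors
\[
\xi=(z^2-\tau\tau',\ \tau',\ z,\ \tau,\ 1)
\]
identify $\D$ with the Siegel upper half space. Up to sign, the unit vectors in $I^\perp$ are $r_{a,b}=(2b,2a,1,0,0)$, and $\la\xi,r_{a,b}\ra=z-a\tau-b$. The stabilizer of $I$ in $\Gamma'$ is an extension of a Fuchsian group, which acts on $\tau$ with quotient curve $B_I$, by a lattice in a Heisenberg group. The centre of this lattice is generated by a translation $\tau'\mapsto\tau'+h$ with $h>0$. The quotient by the centre acts on the $(a,b)$-plane as a lattice of translations $\Lambda_0$. Let $\Pi\subset\R^2$ be the set of $(a,b)$ for which $r_{a,b}$ is a root. It is discrete and $\Lambda_0$-invariant. We may assume that it is not empty, and we let $D=|\Pi/\Lambda_0|/\covol(\Lambda_0)$ be its density.

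If $(\tau,z)$ stays in a compact set and $\im\tau'\to\infty$, then $|e|_x\to0$ for $e\in I$. The roots form finitely many orbits, so for rational $e$ the numbers $\la r,e\ra$ form a discrete set. On the mirror of $r$ we have $|\la r,e\ra|\le|e|_x$. Hence the only mirrors that enter this region for large $\im\tau'$ are those of the $r_{a,b}$. Let $\vartheta(\tau,z)e^{2\pi i\mu\tau'}$ be the leading term of the Fourier--Jacobi expansion of $f$. As a function of $z$, the coefficient $\vartheta$ has order $m_{a,b}$ at $a\tau+b$ for $(a,b)\in\Pi$, and no other zeros or poles. Its transformation law under $\Lambda_0$ and the argument principle give
\[
\sum_{\Pi/\Lambda_0}m_{a,b}=2\mu\covol(\Lambda_0)
\]
(cf.~\cite[Theorem~1.2]{EZ}). The boundary curves of the mirrors over $I$ form a covering of $B_I$ with fibre $\Pi/\Lambda_0$, and along each of them the quasi-pullback has order $\mu h$. By the Cauchy--Schwarz inequality, the contribution of $I$ to $\beta$ is
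\[
\mu h\deg(B_I)\sum_{\Pi/\Lambda_0}m_{a,b}\le\frac{hD}2\deg(B_I)\sum_{\Pi/\Lambda_0}m_{a,b}^2.
\]
Therefore
\begin{equation}\label{eq:beta}
\beta\le\sum_Fm_F^2\sum_B\tfrac12h_BD_B\deg(B),
\end{equation}
where $h_B$ and $D_B$ are the values of $h$ and $D$ for the plane defining $B$.

Now fix $F$ and $B$, and choose the coordinates so that $F=\{z=0\}\cong\Hy^2\times\Hy^2$ has root $r=r_{0,0}$. Let $\Lambda_1$ be the group generated by the differences of points of $\Pi$. The reflections in the roots $r_{a,b}$ act on $\Pi$ as point reflections. Hence $r_{a,b}\in\Gamma r$ for all $(a,b)\in2\Lambda_1$, and $2\Lambda_1$ is a lattice of covolume at most $4/D$. At the point $x=(\tau,0,\tau')$ we have
\[
|r_{a,b}-r|_x^2=\frac2{\im\tau'}\cdot\frac{|a\tau+b|^2}{\im\tau},
\]
and the last factor is a quadratic form of determinant $1$ in $(a,b)$. By Minkowski's theorem, $r$ has an $\e_0$-neighbour in $r+I$ at every point of the region
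\[
H_I=\{\im\tau'\ge16/(D\e_0^2)\}\subset F.
\]
If $\tau$ is chosen so that $2\Lambda_1$ is a square lattice for this form, there are two such neighbours $r+v_1$, $r+v_2$ with $v_1,v_2$ spanning $I$. On $F$ the form $\omega$ is $1/4\pi$ times the sum of the two hyperbolic area forms. So the volume of $H_I$ modulo its stabilizer is $\e_0^2hD\deg(B)/32\pi$.

The isotropic planes in $r^\perp$ form two families, one for each factor of $F$, and distinct planes of one family intersect trivially. Let $I\ne I'$ belong to the same family. Then $H_I$ and $H_{I'}$ are preimages of horodiscs in the same factor. If they meet, they meet at a point with $\tau$ chosen as above. At this point $r$ has $\e_0$-neighbours $r+v_1$, $r+v_2$ and $r+v'$ with $0\ne v'\in I'$. By Lemma~\ref{lem:close}, $v'\in I^\perp\cap r^\perp=I$, a contradiction. So the regions $H_I$ lie in $F^\circ$ and cover each point at most twice. The inner sum in \eqref{eq:beta} is thus at most $32\pi\e_0^{-2}\vol(F^\circ)$.
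\end{proof}

\section{Finiteness theorems}\label{sec:fin}

Let $f$ be a reflective form for a cofinite group $\Gamma$, and put
\[
Q=\sum_Fm_F^2\vol(F)>0.
\]
By Proposition~\ref{prop:id},
\begin{equation}\label{eq:key}
Q\le\sum_{(F,F')}|m_Fm_{F'}|\vol(F\cap F')+\beta.
\end{equation}
Suppose that $n\ge4$, so that $\beta=0$. Using $2|m_Fm_{F'}|\le m_F^2+m_{F'}^2$, the symmetry of the sum, and Proposition~\ref{prop:sparse}(2), we obtain
\[
Q\le\sum_{(F,F')}m_F^2\vol(F\cap F')\le M(n)\,Q.
\]
But $M(n)$ tends to zero exponentially fast. This proves our first theorem.

\begin{theorem}\label{thm:dim}
There is an absolute constant $N$ such that for $n\ge N$ no cofinite subgroup of $\mathrm O(n,2)$ or $\mathrm U(n,1)$, arithmetic or not, has a reflective form.
\end{theorem}

We now fix the dimension. Regard a set of roots as a graph in which two roots are joined if they are not orthogonal. Call the set \emph{real} if its elements can be multiplied by scalars of modulus one so that all inner products become real. Call it \emph{full} if it is connected, spans $V$ and, in the unitary case, is not real. Let $\RR_t(x)$ be the set of roots with $|r|_x\le t$. If a connected component of $\RR_t(x)$ spans $V$, then $\RR_t(x)$ is connected. If $\RR_t(x)$ is full, then so is $\RR_{t'}(x)$ for $t'\ge t$.

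The reflections in a connected spanning set of roots generate a group which acts irreducibly on $V_\C$. Indeed, for each root, an invariant subspace either contains it or is orthogonal to it. By connectedness it contains all the roots or is orthogonal to all of them.

\begin{prop}\label{prop:narrow}
For every $n\ge3$ there is $R=R(n)$ such that, if a cofinite group $\Gamma$ is reflective, then $\RR_R(x)$ is full for some $x\in\D$.
\end{prop}

\begin{proof}
Let $Z=F\cap F'$, with $r,r',U,W$ as before. For $t\ge2$, let $A_t(F,F')$ be the set of $x\in Z$ such that the connected component of $r'$ in $\RR_t(x)$ is contained in $U$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:At}
\sum_{F'}\vol(A_t(F,F'))\le\alpha(t)\vol(F),
\end{equation}
where $\alpha$ depends only on $n$ and $\alpha(t)\to0$ as $t\to\infty$. By Proposition~\ref{prop:sparse}(1), the mirrors $F'$ with $\nu(F\cap F')>\nu_1$ contribute an arbitrarily small multiple of $\vol(F)$ once $\nu_1$ is large. For the others, consider the tubes of size $\sqrt{t/2}$ over the sets $A_t(F,F')$. Let $y$ lie in the tubes of $F_1'$ and $F_2'$, with feet $x_1$ and $x_2$. By \eqref{eq:foot} we have $e^{\rho(x_1,x_2)}\le t$, so $r_2'\in\RR_t(x_1)$. Hence either $r_2'\perp r_1'$ or $F\cap F_2'=F\cap F_1'$. It follows that $y$ lies in at most $n\nu_1$ tubes. These mirrors therefore contribute at most $n\nu_1\vol(F)/v(\sqrt{t/2})$, which proves the claim.

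Now choose $\eta\le\frac16$ with $32\pi\e_0^{-2}\eta\le\frac14$. Choose $T\ge1$ so that Lemma~\ref{lem:furst}(1) holds with this $\eta$ for $d=n-2$ and $d=n-1$. Choose $t\ge2$ with $4\sqrt{\alpha(t)M(n)}\le\frac12$, and put $R=T^2t$. Suppose that $\RR_R(x)$ is not full for any $x$.

\emph{Step 2.} We claim that for every pair $(F,F')$,
\begin{equation}\label{eq:half}
\vol(Z)\le2\vol(A_t(F,F'))+2\vol(A_t(F',F)).
\end{equation}
Apply Lemma~\ref{lem:furst}(1) on $Z$ to the projection to $W$ of the span of the component of $r'$ in $\RR_s(x)$, taken to be $0$ for $s<1$. Do the same for the component of $r$. Then, outside $A_t(F,F')\cup A_t(F',F)$ and a set of relative volume at most $2\eta$, the spans of both components in $\RR_{Tt}(x)$ project onto $W$. If the two components were different, their spans would be orthogonal, and would equal $\K r\oplus W$ and $\K r'\oplus W$. This is impossible. So the components coincide, their span contains $U$, and $\RR_{Tt}(x)$ is connected and spans $V$.

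In the unitary case we apply the lemma once more. Let $\mathcal B_s(x)$ be the space of symmetric complex bilinear forms on $V$ for which all the projections $\pi_a$, $a\in\RR_s(x)$, are self-adjoint. Let $S_s(x)\subset\Sym^2W$ be the annihilator of the restrictions of these forms to $W$. If $\RR_{Tt}(x)$ is connected and spans $V$, then $\dim\mathcal B_{Tt}(x)\le1$ by Schur's lemma, so $S_{Tt}(x)\ne0$. If moreover $\RR_R(x)$ is real, then its roots, suitably normalized, span a real form of $V$. The complex bilinear extension of $\la\ ,\ \ra$ from this real form belongs to $\mathcal B_R(x)$. It is non-degenerate on $W$, because $r$ and $r'$ are among the roots. So $S_R(x)\ne\Sym^2W$. By the lemma, such points have relative volume at most $\eta$.

In both cases $\RR_R(x)$ is full outside $A_t(F,F')\cup A_t(F',F)$ and a set of relative volume at most $3\eta\le\frac12$. Since it is never full, \eqref{eq:half} follows.

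\emph{Step 3.} By \eqref{eq:half} and symmetry, the sum in \eqref{eq:key} is at most
\[
4\sum_{(F,F')}|m_Fm_{F'}|\vol(A_t(F,F')).
\]
By the Cauchy--Schwarz inequality, \eqref{eq:At} and Proposition~\ref{prop:sparse}(2), this is at most
\begin{multline*}
4\Bigl(\sum_{(F,F')}m_F^2\vol(A_t(F,F'))\Bigr)^{1/2}\Bigl(\sum_{(F,F')}m_{F'}^2\vol(F\cap F')\Bigr)^{1/2}\\
\le4\sqrt{\alpha(t)M(n)}\;Q\le\tfrac12Q.
\end{multline*}

In the orthogonal case with $n=3$ we must also bound $\beta$. For $x\in F$, let $S_s(x)$ be the projection to $r^\perp$ of the span of the component of $r$ in $\RR_s(x)$. For $x\in F^\circ$ we have $S_2(x)\ne0$. On the other hand $S_{2T}(x)\ne r^\perp$ for all $x$, since $\RR_{2T}(x)$ is never full. By Lemma~\ref{lem:furst}(1), $\vol(F^\circ)\le\eta\vol(F)$, and Lemma~\ref{lem:bdry} gives $\beta\le\frac14Q$.

So in all cases \eqref{eq:key} gives $Q\le\frac34Q$, a contradiction.
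\end{proof}

To pass to arithmetic we use Breuillard's height gap theorem~\cite{Br}. For a number field $\ell$ and a finite set $\Sigma\subset\GL_m(\ell)$, put
\[
\hat h(\Sigma)=\frac1{[\ell:\Q]}\sum_v[\ell_v:\Q_v]\log^+\lambda_v(\Sigma),
\]
where $\lambda_v(\Sigma)$ is the joint spectral radius of $\Sigma$ at the place $v$. The theorem says that $\hat h(\Sigma)\ge\e(m)>0$ unless the group generated by $\Sigma$ is virtually solvable.

\begin{theorem}\label{thm:fin}
Up to isometry and scaling, there are only finitely many reflective admissible lattices. Here the orthogonal and unitary cases, all fields of definition and all dimensions $n\ge3$ are taken together.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:dim} we may fix $n$. Let $L$ be reflective, and let $\RR_R(x)$ be the full set of roots of $\Gamma_L$ given by Proposition~\ref{prop:narrow}.

This set contains a connected basis of $V$. Indeed, if a connected linearly independent subset does not span $V$, follow a path from it to a root outside its span. The first such root on the path is not orthogonal to the span, and can be added. In the unitary case the basis may be real. It then determines a real form of $V$ up to a scalar, and we add one root none of whose multiples lies in this real form. We obtain a full set of at most $n+2$ roots.

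Choose a reflection of $\Gamma_L$ in each of these roots. Let $\Sigma$ be the resulting set and $\Delta$ the group it generates. The elements of $\Sigma$ preserve $L$. For if a scalar multiple of a reflection preserves $L$, then the scalar is a multiple eigenvalue of an automorphism of $L$, and hence a unit of $\ell$. They satisfy $\|\sigma\|_x\le3R^2$. The group $\Delta$ is irreducible on $V_\C$, so its invariant Hermitian form is unique up to a scalar. This form is indefinite, so $\Delta$ is unbounded.

\emph{The group $\Delta$ is not virtually solvable.} In the unitary case a virtually solvable group fixes a point of the closed ball or preserves a pair of boundary points, and so is reducible. In the orthogonal case, suppose that $\Delta$ is virtually solvable. The identity component of its Zariski closure is then a non-trivial torus, whose weight spaces are permuted transitively by $\Delta$. The weights are non-zero and occur in pairs $\pm\chi$. A reflection moves at most two weight spaces, and only if they are lines. So it can only interchange $\chi$ with $-\chi$. Transitivity forces $\dim V=2$, a contradiction.

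\emph{The degree of $k$ is bounded.} The group $\Delta$ is bounded at all finite places and at all definite infinite places. Hence $\hat h(\Sigma)\le\log(3R^2)/[k:\Q]$, and the height gap theorem bounds $[k:\Q]$ in terms of $n$.

\emph{The traces of $\Delta$ generate $\ell$.} Let $\ell_0\subset\ell$ be the field they generate. It contains the eigenvalues of the reflections in $\Sigma$, and hence the cyclic products
\[
\tr(\pi_{r_1}\cdots\pi_{r_j})=\la r_2,r_1\ra\la r_3,r_2\ra\cdots\la r_1,r_j\ra
\]
of the chosen roots. If all these products are real, then normalizing the roots along a spanning tree shows that the set is real. So in the unitary case $\ell_0\not\subset\R$. If $\ell_0\ne\ell$, there is a non-identity embedding $\ell\to\C$ which fixes $\ell_0$. It is not complex conjugation, so it belongs to a definite place. It takes $\Delta$ to a bounded group with the same character, which is therefore conjugate to $\Delta$. This is impossible.

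\emph{Conclusion.} The trace of a word of bounded length in $\Sigma$ is an algebraic integer of bounded degree, all of whose conjugates are bounded. So it takes only finitely many values. By irreducibility, the words of length at most $(n+2)^2$ span $\operatorname{End}(V_\C)$. Hence the traces of the words of length at most $2(n+2)^2+1$ determine $\Sigma$ up to conjugacy. There are thus finitely many possibilities for the field $\ell$ and for the $\ell$-space $L\otimes\ell$ with the action of $\Sigma$. Each of them determines the invariant form up to scaling. Finally, $L$ is a lattice over the order $\mathcal O_\ell[\Delta]$ in $\operatorname{End}(L\otimes\ell)$. By the Jordan--Zassenhaus theorem~\cite[Theorem~26.4]{Re}, there are only finitely many such lattices up to multiplication by $\ell^*$, and this operation amounts to scaling the form.
\end{proof}

The orthogonal case with $k=\Q$ is the conjecture of Gritsenko and Nikulin. An integral lattice has only finitely many integral rescalings that contain a vector of norm $2$. So we also obtain the result of~\cite{Ma1} in the whole range $n\ge3$.

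\begin{cor}
There are only finitely many even lattices of signature $(n,2)$, $n\ge3$, which carry an automorphic form whose divisor is non-zero and supported on the mirrors of vectors of norm $2$.
\end{cor}

\section{Discussion}\label{sec:disc}

\subsection{}
We have not obtained a numerical value for the constant in Theorem~\ref{thm:dim}. As written, the proof is not effective, since Lemma~\ref{lem:furst} is proved by a compactness argument. The natural question is:

\begin{center}
\emph{What is the largest dimension in which a reflective form exists?}
\end{center}

Borcherds' form of weight $12$ for the even unimodular lattice of signature $(26,2)$ is reflective~\cite{Bor}. So is its restriction to the Eisenstein ball of dimension $13$ studied by Allcock~\cite{All}. We do not know examples in higher dimensions.

\subsection{}
Since we allow meromorphic forms, the results can be read as statements about Picard groups. If $\Gamma$ is not reflective, then on every smooth finite cover $\Gamma'\backslash\D$ the classes of the mirrors and the class of $\mathcal L$ are linearly independent. In particular, $\Gamma$ is reflective whenever the complement of the mirrors in $\Gamma\backslash\D$ has torsion divisor class group. It is also reflective whenever its algebra of automorphic forms is free, because the Jacobian of the generators vanishes only on mirrors (cf.~\cite{MO}). So each of these two situations occurs in bounded dimension only, and for only finitely many admissible lattices up to scaling.

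\subsection{}
Proposition~\ref{prop:narrow} does not assume arithmeticity. It shows that every reflective subgroup of $\mathrm U(n,1)$ contains an irreducible group generated by at most $n+2$ reflections with mirrors at bounded distance from a point. It would be interesting to know whether this can be used to bound the number of non-arithmetic examples. We have also left out $n=2$. There two mirrors meet in a point, and Lemma~\ref{lem:furst} cannot be applied to their intersection.

\subsection{}
The last question of~\cite{Bel} concerns arithmetic subgroups of $\mathrm{PU}(n,1)$ that are generated by complex reflections. This is a different condition from carrying a reflective form, and our theorems say nothing about those groups which have no such form.

\end{document}
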